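\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{convention}{Convention}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\st}{\mathrm{st}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\norm}[1]{\lVert #1\rVert}
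\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal bounds in the structure theorem]{Optimal bounds in the structure theorem for multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis and Host showed that every multiplicative function of modulus at most $1$ is the sum of an approximately periodic function and a function with small Gowers $U^s$-norm. We determine the optimal error term. On $\{1,\dots,N\}$, the removal of major arc frequencies of level $R$ leaves a function of $U^s$-norm $O(R^{-1/2^s+o(1)}+1/\log N)$. Both terms are necessary, and for $s\geq3$ the order of the $o(1)$ is sharp as well. We also show that: $(i)$ the least period that gives accuracy $\ve$ in the theorem of Frantzikinakis and Host is $\exp(\ve^{-2^s+o(1)})$, and $(ii)$ Hal\'asz's inequality holds for all Gowers norms, with optimal exponents. The proofs are effective and use neither nilsequences nor the inverse theorem for the Gowers norms.
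\end{abstract}

\maketitle

\section{Introduction}

Let $\CM$ be the set of multiplicative functions $f\colon\N\to\C$ with $|f|\leq1$. The structure theorem of Frantzikinakis and Host \cite[Theorem 1.1]{FH} provides, for $s\geq2$ and $\ve>0$, integers $Q$ and $R'$ such that, for large $N$, each $f\in\CM$ splits on $[N]:=\{1,\dots,N\}$ as $f=f_\st+f_\un$ with
\begin{equation}\label{E:FH}
|f_\st|\leq1,\qquad |f_\st(n+Q)-f_\st(n)|\leq \frac{R'}N\quad(n\leq N-Q),\qquad \norm{f_\un}_{U^s(\Z_N)}\leq\ve.
\end{equation}
The theorem is qualitative, and it raises two questions.
\begin{enumerate}
\item How many frequencies are needed in $f_\st$ to reach a given accuracy?
\item What accuracy can be reached on an interval of a given length?
\end{enumerate}
For Fourier coefficients, the model answer is the estimate of Montgomery and Vaughan \cite{MV}: on the minor arcs of level $R$ we have $\E_{n\in[N]}f(n)\e(n\alpha)\ll R^{-1/2}(\log R)^{3/2}+1/\log N$. We prove the corresponding statement for every Gowers norm.

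For $R\geq0$, let $\CT_N(R)$ be the space spanned by the functions
\begin{equation}\label{E:T}
n\mapsto\e\Bigl(\Bigl(\frac aq+\frac jN\Bigr)n\Bigr),\qquad 0\leq a<q,\quad (a,q)=1,\quad j\in\Z,\quad q(1+|j|)\leq R.
\end{equation}
Its dimension is at most $2R^2$. For $x\geq16$ put $\CL(x):=\exp(\log x/\log\log x)=x^{o(1)}$.

\begin{theorem}[Optimal structure theorem]\label{T:main}
Let $s\geq2$. There is $C=C(s)$ such that, for all $N\geq3$ and $R\geq16$, every $f\in\CM$ can be written on $[N]$ as $f=f_\st+f_\un$, where $f_\st\in\CT_N(R)$ and
$$
\norm{f_\un}_{U^s[N]}\ll_s R^{-1/2^s}\CL(R)^C+\frac1{\log N}.
$$
\end{theorem}

For $s\geq3$ this is best possible apart from the values of the constants (Theorem~\ref{T:lower}).

\subsection*{Earlier work}
The case of linear phases was refined by de la Bret\`eche and Granville \cite{BG} and by Granville and Lamzouri \cite{GL}. For higher norms, the argument of \cite{FH} rests on the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. Matthiesen \cite{Ma} and He and Wang \cite{HW} obtained logarithmic savings for correlations of multiplicative functions with nilsequences on a fixed nilmanifold, under hypotheses on the distribution in progressions. Klurman and Mangerel \cite{KM} gave effective formulas for the Gowers norms of pretentious functions, and a bound for non-pretentious functions in the case of complexity one.

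The quasipolynomial inverse theorem of Leng, Sah and Sawhney \cite{LSS} has led to strong estimates for specific functions, such as the M\"obius and von Mangoldt functions \cite{Le,Te}, improving on \cite{TT}. For general multiplicative functions, the closest result known to us is due to Xiao \cite[Theorem 1.2]{Xi}. It concerns completely multiplicative $f$ of modulus $1$ with $\norm f_{U^3[N]}\geq\ve$. With $\ell:=2+\log(2/\ve)$ and for $N\geq\exp\exp(C\ell^{431})$, it produces a model $\chi(n)n^{it}$ whose conductor and twist are at most $\exp(C\ell^{431})$. Theorem~\ref{T:halasz} below gives the optimal bound $\ve^{-2^s-o(1)}$ for every $s$, every $N$ and every $f\in\CM$.

\section{Precise statements of the other results}

We fix $s\geq2$ and put $\sigma:=2^{-s}$. Implied constants, and the positive constants $C$ and $c$, depend only on $s$ and may change between occurrences. We write
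$$
\dist_R(v):=\inf\{\norm{v-h}_{U^s[N]}\colon h\in\CT_N(R)\}.
$$
This is a seminorm, and $\dist_0(v)=\norm v_{U^s[N]}$.

\subsection{Optimality}

\begin{theorem}\label{T:lower}
Let $N$ be large and $16\leq R\leq N^{1/10}$. If $s\geq3$, there is $f\in\CM$ with
$$
\dist_R(f)\gg R^{-\sigma}\CL(R)^c+\frac1{\log N}.
$$
For $s=2$ the same holds without the factor $\CL(R)^c$.
\end{theorem}

\subsection{The least period}
In Theorem~\ref{T:main} we do not claim that $f_\st$ is bounded by $1$. That property is recovered in the original form of the structure theorem.

\begin{theorem}\label{T:period}
Let $Q(s,\ve)$ be the least $Q\in\N$ for which there is $R'$ such that \eqref{E:FH} can be achieved for all $f\in\CM$ and all large $N$. Then
$$
\log Q(s,\ve)=\ve^{-2^s+o(1)}\qquad(\ve\to0).
$$
Moreover, there is $Q$ of this size for which \eqref{E:FH} can be achieved for all $N$, with $R'=Q\ve^{-O(1)}$.
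\end{theorem}

\subsection{A Hal\'asz theorem for the Gowers norms}
Let
$$
\DD(f,g;N)^2:=\sum_{p\leq N}\frac{1-\operatorname{Re} f(p)\overline{g(p)}}p.
$$
The next result quantifies the uniformity of aperiodic functions \cite[Theorem 2.5]{FH}.

\begin{theorem}\label{T:halasz}
For $f\in\CM$ and $N\geq3$ let
$$
H:=\sup_{\chi,t}\,\bigl(k(1+|t|)\bigr)^{-\sigma}\exp\bigl(-\DD(f,\chi(n)n^{it};N)^2\bigr),
$$
where $t$ is real and $\chi$ is a primitive character of conductor $k\geq1$. Then
$$
\norm f_{U^s[N]}\ll H\,\CL(16/H)^C.
$$
\end{theorem}

\begin{remarks}
(1) Thus $\norm f_{U^s[N]}\geq\ve$ implies $(k(1+|t|))^{\sigma}e^{\DD^2}\leq\ve^{-1-o(1)}$ for some $\chi$ and $t$.

(2) Characters of prime conductor show that $\sigma$ cannot be increased, by \eqref{E:charlower}. The indicator of the integers with no prime factor below $w$ has mean $\asymp1/\log w$ and $H\ll1/\log w$, so the power of $H$ cannot be increased either.
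\end{remarks}

\subsection{Main ideas and structure of the article}
We split $f$ according to the second largest prime factor of the argument. For each piece $g$ we build a model $g^\sharp$ from twisted characters and Ramanujan sums (Section~\ref{S:model}). The coefficients of the model are absolutely summable up to logarithms. As in the proof of Hal\'asz's theorem by Granville, Harper and Soundararajan \cite{GHS}, this comes from mean value estimates for two Dirichlet polynomials. The exponent $\sigma$ is then inherited from the individual terms, whose norms are estimated in Section~\ref{S:char}.

Since the model may have level far above $R$, any power saving for $g-g^\sharp$ suffices. We obtain one by degree lowering, a strategy that we take from Peluse and Prendiville \cite{PP}. An obstruction to uniformity is encoded by an almost multilinear map (Section~\ref{S:prep}). Bilinear structure forces many dilates of this map to agree, and this makes it trivial (Section~\ref{S:minor}). The comparison of dilates is also the underlying idea of \cite{FH}. The pieces in which the second largest prime factor is small have density about $1/\log N$. We treat them relative to a sieve weight, which avoids any loss of $\log\log N$. The theorems are deduced in Sections~\ref{S:proofs} and~\ref{S:lower}.

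\subsection{Notation and conventions}
We write $\Z_N:=\Z/N\Z$, $\T:=\mathbb R/\Z$, $\e(x):=e^{2\pi ix}$, and $\norm x$ for the distance to the nearest integer. The divisor function is $\tau$, and $c_q$ is the Ramanujan sum. For an $m$-tuple $h$ put
$$
\Delta_hv(x):=\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}v(x+\omega\cdot h),\qquad
\partial_h\phi(x):=\sum_{\omega\in\{0,1\}^m}(-1)^{|\omega|}\phi(x+\omega\cdot h),
$$
where $\mathcal C$ is complex conjugation. On a compact abelian group, $\norm v_{U^r}^{2^r}:=\E_{x,h}\Delta_hv(x)$ with $m=r$. For a periodic function on $\Z$, $\norm\cdot_{U^r}$ is taken over a period. As in \cite{FH},
$$
\norm v_{U^r[N]}:=\norm{v\one_{[N]}}_{U^r(\Z_{3N})}/\norm{\one_{[N]}}_{U^r(\Z_{3N})}.
$$
We put $\norm v_p:=(\E_{n\in[N]}|v(n)|^p)^{1/p}$. We use freely the Gowers--Cauchy--Schwarz inequality, the bounds $\norm v_{U^r[N]}\ll\norm v_{U^{r+1}[N]}\ll\norm v_{2^{r+1}}$, and
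\begin{equation}\label{E:basic}
\norm v_{U^r(\Z_N)}\ll\norm v_{U^r[N]},\qquad |\E_{n\in[N]}\one_J(n)v(n)\e(\theta n)|\ll\norm v_{U^2[N]}\quad(J\text{ an interval}).
\end{equation}
For the first bound in \eqref{E:basic}, note that the periodic extension of $v$ to $\Z_{3N}$ is a sum of three translates of $v\one_{[N]}$. The second is H\"older's inequality on the Fourier side.

If $R\leq N^{1/10}$, two distinct functions in \eqref{E:T} have inner product $O(R^2/N)$ on $[N]$. Their Gram matrix is therefore diagonally dominant for large $N$, and \eqref{E:basic} shows that
\begin{equation}\label{E:coef}
\text{the coefficients of any }h\in\CT_N(R)\text{ are }O(\norm h_{U^2[N]}).
\end{equation}

\section{Gowers norms of characters and Ramanujan sums}\label{S:char}

\subsection{Dirichlet characters}
We use Weil's bounds: $\sum_x\e(g(x)/p)\ll\sqrt p$ for a non-constant rational function $g$ over $\mathbb F_p$ of bounded degree, and $\sum_x\chi(g(x))\ll\sqrt p$ if moreover $g$ has a simple zero and $\chi$ is non-principal. Prime powers are handled by a descent of the kind introduced by Hua.

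\begin{proposition}\label{P:char}
If $\chi$ is primitive of conductor $k$, then $\norm\chi_{U^s}\leq\tau(k)^Ck^{-\sigma}$.
\end{proposition}

\begin{proof}
The norm is multiplicative over coprime periods. So it suffices to show that $\norm\chi_{U^s}^{2^s}\ll\kappa^{O(1)}p^{-\kappa}$ when $k=p^\kappa$. We work on the ring $\CO$ of $p$-adic integers and use
$$
\norm F_{U^r}^{2^r}=\E_{h\in\CO^{r-1}}|\E_x\Delta_hF(x)|^2.
$$

\emph{Bounded primes.} Fix an integer $b$ that is large in terms of $s$. We may assume that $\kappa>b$. By the triangle inequality and dilation by units, it suffices to bound the norm of
$$
y\mapsto\chi(1+p^by)=\e\bigl(ap^{-\kappa}\log(1+p^by)\bigr),
$$
where $a$ is a unit. For $h\in\CO^{s-1}$, the power series of the logarithm gives
$$
\partial_h\log(1+p^by)=\mathrm{const}\pm(s-1)!\,p^{bs}h_1\cdots h_{s-1}\,(y+pE(y)),
$$
with $E$ an integral power series. The map $y\mapsto y+pE(y)$ preserves measure. Hence the average over $y$ vanishes unless $p^{\kappa-O(1)}$ divides $h_1\cdots h_{s-1}$. Such $h$ have measure $O(\kappa^sp^{-\kappa})$.

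\emph{Large primes.} Put $\phi_0:=\log$ and $\phi_d(x):=x^{-d}$ for $d\geq1$. A function of type $(0,\kappa)$ is a primitive character modulo $p^\kappa$. For $d\geq1$, a function of type $(d,\kappa)$ is $\e(ap^{-\kappa}\phi_d)$, with $a$ a unit, restricted to the units. For $\kappa\geq2$, a function of type $(0,\kappa)$ is $\e(ap^{-\kappa}\phi_0)$ times a character modulo $p$, again with $a$ a unit. We prove by induction on $r\geq1$ that
\begin{equation}\label{E:type}
\norm F_{U^r}^{2^r}\ll\kappa^{O(1)}p^{-\kappa}\qquad\text{if $F$ has type $(d,\kappa)$ and $r+d\leq s$.}
\end{equation}
For $\kappa=1$ this follows from Weil's bounds, because the points $\omega\cdot h$ are distinct modulo $p$ outside a set of $h$ of measure $O(1/p)$.

Let $\kappa\geq2$ and $h\in\CO^{r-1}$. Let $\Omega$ be the set of $x$ for which all the $x+\omega\cdot h$ are units, and let $g:=\partial_h\phi_{d+1}$. We claim that
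\begin{equation}\label{E:sublevel}
|\E_x\Delta_hF(x)|^2\ll\kappa^2M_h,\qquad M_h:=\sum_{j=0}^\kappa p^{j-\kappa}\operatorname{meas}\{x\in\Omega\colon p^j\mid g(x)\}.
\end{equation}
This implies \eqref{E:type}. Indeed, for $r=1$ only $j=0$ contributes. For $r\geq2$, the mean over $h$ of the measure in \eqref{E:sublevel} equals
$$
p^{-j}\sum_{a\bmod p^j}\norm{\one_{\CO^\times}\e(ap^{-j}\phi_{d+1})}_{U^{r-1}}^{2^{r-1}},
$$
which is $\ll\kappa^{O(1)}p^{-j}$ by induction.

To prove the claim, let $\mu$ be the valuation of $\prod h_j$, which we may assume finite. Let $t$ be the number of $h_j$ divisible by $p$, and let $h'$ consist of the other coordinates. If $i\in\{d,d+1\}$ and $i+t\geq1$, Taylor's formula gives, on $\Omega$,
\begin{equation}\label{E:taylor}
\partial_h\phi_i\equiv u\,p^\mu\,\partial_{h'}\phi_{i+t}\pmod{p^{\mu+1}},\qquad u\text{ a constant unit}.
\end{equation}
The product $\prod(1-T^{h'_j})$ vanishes at $T=1$ to order less than $p$, so it is non-zero in $\mathbb F_p[T]/(T^p-1)$. Thus the poles of $\partial_{h'}\phi_{i+t}$ do not all cancel modulo $p$, and its reduction is non-constant.

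If $\mu\geq\kappa$, then $M_h\gg1$. If $\mu=\kappa-1$, then $M_h\gg1/p$. In that case $t\geq1$ and $\Delta_hF=\e(a'\partial_{h'}\phi_{d+t}/p)$ on $\Omega$ for a unit $a'$, so Weil's bound applies.

Suppose that $\mu\leq\kappa-2$. For a ball $B=x_0+p^\rho\CO\subset\Omega$ with $\rho\geq1$, write $g(x_0+p^\rho y)=p^{\mu(B)}g_B(y)$, where $g_B$ is an integral power series with non-zero reduction $\bar g_B$. The function $g$ is a polynomial of degree $O(1)$ divided by powers of the units $x+\omega\cdot h$. Hence $\bar g_B$ is a polynomial of degree $O(1)$, and the $i$-th coefficient of $g_B$ has valuation at least $i-O(1)$. As $p$ is large, the primitive $G_B$ of $g_B$ is integral and reduces to the primitive of $\bar g_B$. On $B$, the function $\Delta_hF$ is a constant multiple of
$$
\e(a'p^{-n(B)}G_B(y)),\qquad n(B):=\kappa-\rho-\mu(B),
$$
with $a'$ a unit. If $n(B)\geq1$ and $\bar g_B$ is constant, its integral over $B$ vanishes. If $n(B)\geq2$, then only those classes of $y$ modulo $p$ that are roots of $\bar g_B$ contribute, as one sees by shifting $y$ by multiples of $p^{n(B)-1}$.

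Start from the classes modulo $p$ in $\Omega$. By \eqref{E:taylor}, all but $O(1)$ of them have $\mu(B)=\mu$ and $\bar g_B$ constant, so they contribute zero. Repeatedly replace each ball with $n(B)\geq2$ by the sub-balls $B'$ belonging to the roots of $\bar g_B$. The degree of $\bar g_{B'}$ is at most the multiplicity of the root. So there are $O(1)$ balls of each radius, and we end with $O(\kappa)$ balls, each having $\rho\leq\kappa-1$ and $n(B)\leq1$.

If $n(B)\leq0$, the integral over $B$ is at most $p^{-\rho}$, and the term $j=\kappa-\rho$ gives $M_h\geq p^{-2\rho}$. If $n(B)=1$, the integral is $O(p^{-\rho-1/2})$ by Weil's bound, and the term $j=\kappa-\rho-1$ gives $M_h\geq p^{-2\rho-1}$. This proves \eqref{E:sublevel}.
\end{proof}

\subsection{Ramanujan sums}
Put $\gamma_r:=c_r/r$, so that $|\gamma_r(n)|\leq(n,r)/r$.

\begin{lemma}\label{L:ram}
Let $\ell\geq2$ and $D>0$. If $(a_r)$ is finitely supported and $|a_r|\leq\tau(r)^3$, then $\norm{\sum_{r\geq D}a_r\gamma_r}_{U^\ell}\ll_\ell D^{-1/2^\ell}$.
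\end{lemma}

\begin{proof}
The $2^\ell$-th power of the norm is at most
$$
D^{-1}\sum_{(r_\omega)}\Bigl|\E_{x,h}\prod_\omega\gamma_{r_\omega}(x+\omega\cdot h)\Bigr|\prod_\omega\tau(r_\omega)^3r_\omega^{1/2^\ell},
$$
and the sum is an Euler product. Consider $r_\omega=p^{b_\omega}$ with $b:=\max b_\omega\geq1$. Fourier expansion shows that the average vanishes unless the vectors $(1,\omega)$ with $b_\omega=b$ are linearly dependent modulo $p$. Any three of the vectors $(1,\omega)$ are independent modulo $p$. So we may assume that three vertices have $b_\omega=b$, and the corresponding points are independent and uniform modulo $p^b$. Since $|\gamma_r|\leq1$ and $\E|\gamma_{p^b}|\leq2p^{-b}$, the average is at most $8p^{-3b}$. The Euler factor is therefore $1+O(\sum_{b\geq1}b^{O(1)}p^{-2b})=1+O(p^{-2})$.
\end{proof}

\subsection{Archimedean characters}
We use the Kusmin--Landau inequality: if $\phi'$ is monotone and $\norm{\phi'}\geq\lambda$ on an interval, then the sum of $\e(\phi(n))$ over that interval is $O(1/\lambda)$.

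\begin{lemma}\label{L:arch}
Let $|t|,T\leq N^{1/10}$. There is $W(n)=\sum_{|j|\leq T}w_j\e(jn/N)$, with $|w_j|\leq1$ and with $W=0$ if $T\leq1+|t|$, such that
$$
\norm{n^{it}-W}_{U^s[N]}\ll\max(1+|t|,T)^{-\sigma}\log(2+|t|).
$$
\end{lemma}

\begin{proof}
Let $\sqrt N\leq X\leq N$ and $h\in[X]^{s-1}$. The derivative of $\partial_h\log x$ is monotone. On the support of $\Delta_h(n^{it}\one_{[X]})$, its modulus lies between $h_1\cdots h_{s-1}/X^s$ and $2^s/x$. Estimating the terms $n\leq2^s|t|$ trivially, we get
$$
\sum_n\Delta_h(n^{it}\one_{[X]})(n)\ll|t|+X\min\Bigl(1,\frac{X^{s-1}}{|t|h_1\cdots h_{s-1}}\Bigr).
$$
The mean of the minimum over $h$ is $\ll(\log(2+|t|))^{s-1}/(1+|t|)$. Changing the signs of the $h_i$ does not alter the modulus of the sum, and the $h$ with a zero coordinate are negligible. Hence
\begin{equation}\label{E:nit}
\norm{n^{it}\one_{[X]}}_{U^s[N]}\ll(X/N)^\sigma(1+|t|)^{-\sigma}\log(2+|t|).
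\end{equation}
If $T\leq1+|t|$, take $X=N$. Otherwise take $X:=\lceil N(1+|t|)/T\rceil$, and let $W$ be the Fourier series of $n^{it}\one_{(X,N]}$ on $\Z_N$, truncated at $|j|\leq T$. By Kusmin--Landau, the coefficients with $T<|j|\leq N/2$ are $O(1/|j|)$. By the Hausdorff--Young inequality, $\norm{n^{it}\one_{(X,N]}-W}_{2^s}\ll T^{-\sigma}$. Now add \eqref{E:nit}.
\end{proof}

\begin{lemma}\label{L:tensor}
Let $2\leq\ell\leq4s$ and $P=\sum a_jP_j$, where $\sum|a_j|\leq D$ and each $P_j$ is bounded by $1$ and has period at most $D$. Let $W$ be supported in $[X]$, with total variation at most $D$. Then
$$
\norm{PW}_{U^\ell[X]}\leq\norm P_{U^\ell}\norm W_{U^\ell[X]}+O(D^CX^{-1/2^\ell}).
$$
\end{lemma}

\begin{proof}
Expand the $2^\ell$-th power of the norm. In each term, the periodic factors have a common period $L\leq D^{2^\ell}$. Shifting $(x,h)$ in these factors by an element of $[L]^{\ell+1}$ changes the normalized sum by $O(D^C/X)$. Averaging over all such shifts separates the periodic factors from $W$.
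\end{proof}

\section{Minor arcs: preparatory work}\label{S:prep}

\begin{convention}
Let $K\geq2$ be a parameter. \emph{Few} means at most $K^{O(1)}$, and \emph{dense} means of proportion at least $K^{-O(1)}$. The definitions below carry such exponents implicitly, uniformly over any family of maps under consideration. Exponents in a conclusion depend only on $s$ and on the exponents in the hypotheses. In a hypothesis such as $A\geq K^C$, the constant $C$ is large in terms of the other exponents. Always $0\leq m\leq s-2$.
\end{convention}

\subsection{Almost multilinear maps}

\begin{definition}
A map $S_1\times\dots\times S_m\to\T$ is \emph{split} if it is a sum of $m$ maps, the $i$-th of which does not depend on the $i$-th variable. (For $m=0$ this means zero.) It is \emph{degenerate} if there are few split maps such that, at each point, it agrees with one of them.

Let $G$ be $\Z$ or a finite cyclic group. A map $\psi\colon G^m\to\T$ is \emph{almost multilinear} if, for each $i$ and all fixed $h_{i+1},\dots,h_m$, the \emph{defect}
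$$
\psi(\dots,h_i+h_i',\dots)-\psi(\dots,h_i,\dots)-\psi(\dots,h_i',\dots)
$$
is degenerate in the $i$ variables $h_1,\dots,h_{i-1},(h_i,h_i')$.

A map $\Z^m\to\T$ is \emph{negligible at scale $(X_0,\dots,X_m)$}, where $X_i\geq1$, if on the box $\prod_{i=1}^m[-X_i,X_i]$ it is within $K^{O(1)}/X_0$ of a degenerate map. \emph{Scale $X$} means that all the $X_i$ equal $X$.
\end{definition}

All these classes are closed under bounded sums and differences. Degeneracy is preserved by substitutions that act on each variable separately. For $m\geq1$, a map is degenerate if all its slices $\psi(\cdot,h_m)$ are degenerate, or if it has few distinct slices. In particular, the defects of an almost multilinear map are degenerate as functions of all their variables.

We also use Ruzsa's covering argument: if $A$ is dense in a finite cyclic group or an interval, then this group or interval lies in $T+A-A$ for a set $T$ of few of its elements. To see this, take $T$ maximal such that the sets $t+A$ are disjoint.

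\begin{lemma}[Rigidity]\label{L:rigid}
Suppose that an almost multilinear map $\psi$ on $\Z^m$ is within $K^{O(1)}/X_0$ of a split map on a dense subset $E$ of the box. Then it is negligible at scale $(X_0,\dots,X_m)$. The value $X_0=\infty$ is allowed.
\end{lemma}

\begin{proof}
We use induction, the case $m=0$ being trivial. Let $E_a$ be the slice of $E$ at $h_m=a$. By Cauchy--Schwarz there are $a_0$ and a dense set $A$ such that $E_a\cap E_{a_0}$ is dense for all $a\in A$. On this intersection $\psi(\cdot,a)-\psi(\cdot,a_0)$ is close to a split map in $m-1$ variables, because the summand that is independent of $h_m$ cancels. So this difference is negligible. Write each $h_m\in[-X_m,X_m]$ as $t+a-a'$ with $t\in T$ and $a,a'\in A$. Up to two defects,
$$
\psi(\cdot,h_m)=\psi(\cdot,t)+\bigl(\psi(\cdot,a)-\psi(\cdot,a')\bigr).
$$
The first term has few distinct slices and the second has negligible slices.
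\end{proof}

The next lemma starts from an argument of Gowers \cite[Section 6]{Go}. It continues with a Balog--Szemer\'edi--Gowers argument in which equality is replaced by a weaker relation, an idea due to Mili\'cevi\'c \cite{Mi}. The use of popular differences follows \cite{Ta}.

\begin{lemma}[Extension]\label{L:ext}
Let $G=\Z_M$, let $F_\omega\colon G\to\C$ be bounded by $1$, and put $F_h(x):=\prod_{\omega\in\{0,1\}^m}F_\omega(x+\omega\cdot h)$. Suppose that $E\subset G^m$ is dense and that $\phi\colon E\to M^{-1}\Z/\Z$ satisfies $|\E_xF_h(x)\e(\phi(h)x)|\geq K^{-O(1)}$ for $h\in E$. Then $\phi$ agrees on a dense subset of $E$ with an almost multilinear map on $G^m$.
\end{lemma}

\begin{proof}
We use induction, the case $m=0$ being trivial. Write $h=(h',a)$. For $a$ in a dense set $A$, induction gives an almost multilinear map $\psi_a$ on $G^{m-1}$ that agrees with $\phi(\cdot,a)$ on a dense set $E_a$.

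For a dense set of $h'$, the set $A_{h'}:=\{a\colon h'\in E_a\}$ is dense. For fixed $h'$ we have $F_h(x)=F'(x)F''(x+a)$. Squaring the hypothesis and averaging over $a\in A_{h'}$ gives
$$
K^{-O(1)}\leq\E_{t,x,a}\Delta_tF'(x)\Delta_tF''(x+a)\one_{A_{h'}}(a)\e(-\phi(h',a)t)\leq\E_t\norm{\one_{A_{h'}}\e(\phi(h',\cdot)t)}_{U^2}.
$$
So $\phi(h',\cdot)$ respects a dense set of additive quadruples in $A_{h'}$. Consequently, for a dense set of quadruples with $a_1-a_2=a_3-a_4$, the map $\psi_{a_1}-\psi_{a_2}-\psi_{a_3}+\psi_{a_4}$ vanishes on a dense set. By Lemma~\ref{L:rigid} it lies in the set $\CD$ of maps on $G^{m-1}$ that are degenerate with a suitable fixed exponent.

Write $j\CD$ for the $j$-fold sumset. We use the following packing principle. Suppose that each member $v$ of a family of maps is given a dense subset $L_v$ of a fixed finite set, and that $L_v\cap L_{v'}\neq\emptyset$ implies $v-v'\in j\CD$. Then the family is covered by few translates of $j\CD$. Indeed, take a maximal disjoint collection of the sets $L_v$.

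\emph{Step 1.} For each $d\in G$ choose the pair $(a_3,a_4)$ of difference $d$ that occurs in the most quadruples, and put $\theta(d):=\psi_{a_3}-\psi_{a_4}$. The bipartite graph of pairs $(a,b)$ with $\psi_a-\psi_b\in\theta(a-b)+\CD$ is dense. By \cite[Corollary 6.20]{TV}, there are dense sets $A',A''$ such that any $a\in A'$ and $b\in A''$ are joined by at least $K^{-O(1)}M^2$ paths of length three. Hence, for $a,a'\in A'$, a dense set of solutions of $d_1-d_2+\dots-d_6=a-a'$ satisfies
$$
\psi_a-\psi_{a'}\in\theta(d_1)-\theta(d_2)+\dots-\theta(d_6)+6\CD.
$$
By packing, for each $d$ there is a set $T_d$ of few maps such that $\psi_a-\psi_{a'}\in T_d+12\CD$ whenever $a,a'\in A'$ and $a-a'=d$.

\emph{Step 2.} Call $(a,a')\in A'^2$ \emph{popular} if at least $K^{-O(1)}M$ pairs $(b,b')\in A'^2$ satisfy
$$
b-b'=a-a',\qquad \psi_b-\psi_{b'}\in\psi_a-\psi_{a'}+24\CD.
$$
Step 1 divides the pairs into $K^{O(1)}M$ classes, so at least half of the pairs are popular. Choose $a_0$ and a dense set $A_0\ni a_0$ such that $(a,a_0)$, and hence $(a_0,a)$, is popular for all $a\in A_0$.

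Fix $d\in G$. Consider the sums $v=\sum_{i\in\Z_6}(\psi_{a_i}-\psi_{a_i'})$ over six popular pairs with $\sum(a_i-a_i')=d$. Replace each pair by one of its pairs $(b_i,b_i')$, and regroup the sum as $\sum(\psi_{b_i}-\psi_{b'_{i+1}})$. With $d_i:=b_i-b'_{i+1}$ we get $\sum d_i=d$ and $v\in\sum t_i+O(1)\CD$ for some $t_i\in T_{d_i}$. The $d_i$ and $b_1$ determine all the $b_i$. Thus $v$ receives at least $K^{-O(1)}M^5$ labels $(d_i,t_i)_i$, out of $K^{O(1)}M^5$ possible ones. By packing, these sums are covered by few translates of $O(1)\CD$.

\emph{Step 3.} Write $G=T+A_0-A_0$, where $T\ni a_0$ has few elements. For each $x\in G$ fix a representation $x=t+a-a'$, taking $(t,a,a')=(a_0,x,a_0)$ if $x\in A_0$. Define $\psi(\cdot,x):=\psi_a-\psi_{a'}+\psi_{a_0}$. The slices of $\psi$ are almost multilinear, and $\psi(\cdot,x)=\psi_x$ for $x\in A_0$. The defect in the last variable is $-\psi_{a_0}$ plus a sum as in Step 2, with $d\in T+T-T$. It therefore lies in few translates of $O(1)\CD$, and so it is degenerate.
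\end{proof}

\subsection{Dilations}
For $u=(u_0,\dots,u_m)\in\N^{m+1}$ and $a\in\N$ put
$$
\psi_u(h):=u_0\,\psi(u_1h_1,\dots,u_mh_m),\qquad \psi_{[a]}:=\psi_{(a,\dots,a)}.
$$
If $\psi$ is almost multilinear, then so is $\psi_u$, with the same exponents. Moreover, $u\mapsto\psi_u$ is additive in each $u_i$ modulo degenerate maps.

\begin{lemma}\label{L:scale}
Let $m\geq1$ and let $\psi$ be almost multilinear on $\Z^m$.
\begin{enumerate}
\item If $\psi$ is negligible at scale $(u_iX_i)_i$, then $\psi_u$ is negligible at scale $(X_i)_i$.
\item Fix $i$ and the scales $X_j$ for $j\neq i$. Let $u_i=M$ and $u_j=1$ for $j\neq i$. If $\psi$ is negligible for $X_i=M$ and $\psi_u$ is negligible for $X_i=X$, then $\psi$ is negligible for $X_i=MX$.
\item Negligibility is unaffected if the $X_i$ are multiplied by $K^{O(1)}$. If all $u_i\leq K^{O(1)}$, then $\psi_u$ is negligible at a given scale if and only if $\psi$ is.
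\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. For (2) with $i\geq1$, write $h_i=Mh'+h''$ with $|h'|\leq X$ and $|h''|\leq M$, and use the degeneracy of the defect.

For (2) with $i=0$, subtract a degenerate map from $\psi$ so as to leave a real function $\epsilon$ with $|\epsilon|\leq K^{O(1)}/M$. Modulo $1$, the function $M\epsilon$ is within $K^{O(1)}/X$ of a degenerate map. Lift each summand of the split maps involved to $[0,1)$. This gives $M\epsilon=\eta+n+O(K^{O(1)}/X)$, where $\eta$ is a real-valued degenerate map and $n$ takes few integer values. Now divide by $M$.

Every map is negligible at a scale in which some $X_i$ is at most $K^{O(1)}$. So (3) follows from (1) and (2), one coordinate at a time.
\end{proof}

\begin{proposition}\label{P:dil}
Let $m\geq1$ and $K^C\leq A\leq B$, and let $\psi$ be almost multilinear on $\Z^m$. Suppose that $\psi_{[a]}-\psi_{[a_0]}$ is negligible at scale $B$ for all $a$ in a dense set $\CA\subset(A,2A]$. Then $\psi$ is negligible at scale $AB$.
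\end{proposition}

\begin{proof}
Put $r:=m+1$ and $J:=r(4r)^r$. Consider a complex $r\times J$ matrix $(x_{ij})$ with no zero entry. Divide the circle into $4r$ equal arcs. There are $r$ columns whose entries, in each row, have their arguments in the same arc. All terms of the permanent of these columns lie in a sector of angle $\pi/2$, so this permanent is non-zero. By the Nullstellensatz, the ideal of $\Z[x_{ij}]$ generated by the $r\times r$ permanents contains $c_0\prod x_{ij}^{\,b}$ for some positive integers $c_0,b=O(1)$.

\emph{Step 1: $\psi_{[v]}$ is negligible at scale $B$ for all $1\leq v\leq A/L$, for some $L\leq K^{O(1)}$.} The set $\CA$ has density $\gg|\CA|/A$ in some progression of step $v$ and length $L$. Take $L$ to be a large enough power of $K$. By Hilbert's cube lemma (choose a popular difference $J$ times), $\CA$ contains all the points $a_1+v\sum_{j\leq J}\omega_j\ell_j$ with $\omega\in\{0,1\}^J$, for some $a_1$ and some $1\leq\ell_j\leq L$.

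Take the alternating sum of $\psi_{[a]}$ over an $r$-dimensional face of this cube, with set of directions $S$. It is negligible at scale $B$. By additivity, it equals
$$
\sum_{\pi}(\psi_{[v]})_{(\ell_{\pi(0)},\dots,\ell_{\pi(m)})}
$$
modulo degenerate maps, where $\pi$ runs over the bijections $\{0,\dots,m\}\to S$. Let $x_{ij}$ act on maps by the dilation $u$ with $u_i=\ell_j$ and all other entries $1$. These operators are additive and commute. By Lemma~\ref{L:scale}(3), they preserve negligibility of almost multilinear maps. We have just seen that each permanent sends $\psi_{[v]}$ to a negligible map. Hence so does $c_0\prod x_{ij}^{\,b}$, and Lemma~\ref{L:scale}(3) completes the step.

\emph{Step 2: if $\phi$ is almost multilinear, $M^r\leq X$, and $\phi_{[1+jM]}$ is negligible at scale $X$ for $0\leq j\leq r$, then $\phi$ is negligible at scale $MX$.} For $\lambda\in\{0,\dots,r\}^r$ let $\phi^\lambda$ be the dilate of $\phi$ by $(M^{\lambda_i})_i$. Modulo degenerate maps,
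$$
\phi_{[1+jM]}=\sum_{d=0}^rj^d\sum_{|S|=d}\phi^{\one_S}.
$$
By Vandermonde's determinant and Lemma~\ref{L:scale}(3), each inner sum is negligible at scale $X$. Put $X':=X/M^{r-1}\geq M$. By Lemma~\ref{L:scale}(1),
\begin{equation}\label{E:sym}
\sum_{|S|=d}\phi^{\lambda'+\one_S}\ \text{ is negligible at scale $X'$ for all }\lambda'\in\{0,\dots,r-1\}^r.
\end{equation}
We show by induction on $\sum\lambda_i^2$ that every $\phi^\lambda$ is negligible at scale $X'$. The $r$ entries of $\lambda$ omit some value in $\{0,\dots,r\}$. Let $S_0$ be the set of indices whose entries exceed this value. Apply \eqref{E:sym} with $\lambda':=\lambda-\one_{S_0}$ and $d:=|S_0|$. The term $S=S_0$ is $\phi^\lambda$. Every other term is obtained by moving units from entries of $\lambda$ to entries that are smaller by at least $2$, and this decreases $\sum\lambda_i^2$. The induction is complete. Applying Lemma~\ref{L:scale}(2) $r$ times in each coordinate, we find that $\phi$ is negligible at scale $M^rX'=MX$.

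\emph{Conclusion.} Let $M:=\lfloor(A/L)^{1/r}/(r+1)\rfloor$, so that $1\leq M^r\leq B$. By induction on $n=0,\dots,r$, the map $\psi_{[v]}$ is negligible at scale $M^nB$ for all $v\leq((r+1)M)^{r-n}$. The case $n=0$ is Step 1, and the inductive step is Step 2 with $\phi=\psi_{[v]}$. Since $M^r\gg A/L$, the case $n=r$ gives the result.
\end{proof}

\section{Minor arcs: the discorrelation estimate}\label{S:minor}

\subsection{Correlation with a map}
For $v$ supported in $[X]$ and $\psi\colon\Z^m\to\T$, let
$$
\Lambda_X(v;\psi):=\sup\ \E_{h\in[X]^m}\Bigl|\frac1X\sum_xv(x)\,\e(\psi(h)x)\prod_{i=1}^mb_i(x+h_1+\dots+h_m,h)\Bigr|.
$$
The supremum is over functions $b_i(z,h)$ that are bounded by $1$ and, for fixed $z$, do not depend on $h_i$. This is a seminorm in $v$, bounded by $\E_{[X]}|v|$. Put
$$
V_d(\theta):=\frac1X\sum_x\Delta_dv(x)\e(\theta x),\qquad \square\psi(h,h'):=\sum_{\omega\in\{0,1\}^m}(-1)^{|\omega|}\psi(h^\omega),
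$$
where $h^\omega_i$ is $h_i$ if $\omega_i=0$ and $h_i'$ otherwise. For fixed $h'$, the map $\square\psi(\cdot,h')-\psi$ is split.

\begin{lemma}\label{L:Lambda}
\leavevmode
\begin{enumerate}
\item Suppose that $m\geq1$, $\E_{[X]}|v|\leq K^{O(1)}$, and $\psi-\psi'$ is negligible at scale $X$. If $\Lambda_X(v;\psi)\geq K^{-O(1)}$, then $\Lambda_X(v;\psi')\geq K^{-O(1)}$.
\item $\Lambda_X(v;\psi)^{2^m}\ll\E_{h,h'\in[X]^m}|V_{h-h'}(\square\psi(h,h'))|$.
\item With $I_j:=[j/X,(j+1)/X)$, we have
$\E_{h,h'}\sum_{j\in\Z_X}\sup_{I_j}|V_{h-h'}|^4\ll\norm v_{U^{m+2}[X]}^{2^{m+2}}$.
\item $\Lambda_X(v;\psi)\ll\norm v_{U^{m+2}[X]}$ and $\Lambda_X(v;0)\ll\norm v_{U^{m+1}[X]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Substitute $z=x+\sum h_i$. This replaces $\e(\psi(h)x)$ by $\e(\psi(h)z)$, up to a factor that depends only on $h$. A split summand of $\psi$ can thus be absorbed in the $b_i$, and a degenerate summand changes $\Lambda_X$ by a factor of at most $K^{O(1)}$. An error of size $K^{O(1)}/X$ can be rounded to a multiple of $K^{-C}/X$. The rounded error takes few values, and the rest changes $\Lambda_X$ by at most $K^{O(1)-C}$. This proves (1).

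For (2), write the modulus as a factor $b_0(h)$. For each $z$, apply Cauchy--Schwarz in $h_1,\dots,h_m$ to remove $b_1,\dots,b_m$, and then apply H\"older's inequality in $z$, which takes $O(X)$ values. For (3), apply the large sieve inequality to $V_d^2$ and sum over $d$. Part (4) follows from (2), (3) and H\"older's inequality.
\end{proof}

We call $\psi$ \emph{major} if $m\geq1$ and $\psi$ is negligible at scale $N$, or if $m=0$ and $\norm{q\psi}\leq K^{O(1)}/N$ for some $1\leq q\leq K^{O(1)}$.

\begin{proposition}\label{P:bil}
Let $K^C\leq A\leq\sqrt N$ and $B:=\lceil3N/A\rceil$. Let $\beta\colon[B]\to\C$ satisfy $\norm{\,|\beta|\,}_{U^{m+2}[B]}\leq K$, and put $v_a(n):=a\,\beta(n/a)\one_{a\mid n}\one_{[N]}(n)$. If $\psi$ is almost multilinear and
$$
\sum_{A<a\leq2A}\Lambda_{3N}(v_a;\psi)\geq K^{-O(1)}A,
$$
then $\psi$ is major.
\end{proposition}

\begin{proof}
Each term is $\ll\E|\beta|\ll K$, so a dense set $\CA$ of $a$ has $\Lambda_{3N}(v_a;\psi)\geq K^{-O(1)}$. For such $a$, write $h=ah'-r$ with $h'\in[B]^m$ and $0\leq r_i<a$, and fix the best $r$. The map $h'\mapsto a\psi(ah'-r)$ differs from $\psi_{[a]}$ by a degenerate map. Hence
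$$
\Lambda_B(\beta\one_{[N/a]};\psi_{[a]})\geq K^{-O(1)}.
$$
By the pigeonhole principle, we may assume that $B^{-1}\sum_{b\leq N/a}|\beta(b)|$ varies by at most $K^{-C'}$ over $a\in\CA$, with $C'$ large. We can then replace all the functions $\beta\one_{[N/a]}$ by one of them, say $v$, and $\norm v_{U^{m+2}[B]}\leq K$.

By parts (2) and (3) of Lemma~\ref{L:Lambda} and H\"older's inequality, there is $\eta\geq K^{-O(1)}$ such that, for each $a\in\CA$, we have $|V_{h-h'}(\square\psi_{[a]}(h,h'))|\geq\eta$ on a dense set of $(h,h')$. Attach to $a$ the triples $(h,h',j)$ with $(h,h')$ in this set and $\square\psi_{[a]}(h,h')\in I_j$. By part (3), at most $K^{O(1)}B^{2m}$ triples occur altogether. By Cauchy--Schwarz, there are $a_0$ and a dense set of $a$ for which
$$
\norm{\square(\psi_{[a]}-\psi_{[a_0]})(h,h')}\leq1/B\quad\text{on a dense set of }(h,h').
$$
If $m\geq1$, fix $h'$ and apply Lemma~\ref{L:rigid}, and then Proposition~\ref{P:dil}.

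If $m=0$, then $\norm{(a-a_0)\psi}\leq1/B$ for a dense set of $a$. We use Vinogradov's lemma \cite[Lemma 3.2]{GT}: if $\norm{a\theta}\leq\epsilon$ for at least $\delta A$ integers $|a|\leq A$, where $\epsilon$ and $1/A$ are at most $\delta/100$, then $\norm{q\theta}\ll\delta^{-O(1)}\epsilon/A$ for some $1\leq q\ll\delta^{-O(1)}$. This shows that $\psi$ is major.
\end{proof}

\subsection{Detecting non-uniformity}
The first part of the next proof is the densification argument of Conlon, Fox and Zhao \cite{CFZ}; see also \cite{DK} and \cite[Section 8]{TT}.

\begin{lemma}\label{L:detect}
Let $\nu\geq0$ satisfy $\norm{\nu-1}_{U^{4s}[3N]}\leq K^{-C}$. Let $u$ be supported in $[N]$, with $|u|\leq K^{O(1)}(\nu+1)$ and $\norm u_{U^{m+2}[N]}\geq K^{-O(1)}$. Then $\Lambda_{3N}(u;\psi)\geq K^{-O(1)}$ for some almost multilinear $\psi$.
\end{lemma}

\begin{proof}
Put $\ell:=m+2$ and work on $\Z_{3N}$, identified with $[3N]$. After scaling, $|u|\leq\nu+1$. Suppose that functions $f_\omega$, $\omega\in\{0,1\}^\ell$, are bounded by $\nu+1$ and have Gowers inner product of modulus at least $K^{-O(1)}$. We claim that any one of them can be replaced by a function bounded by $1$, keeping a lower bound of this form. By symmetry, it suffices to treat $f_0$.

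Let $D(x):=\E_h\prod_{\omega\neq0}\mathcal C^{|\omega|}f_\omega(x+\omega\cdot h)$. By Cauchy--Schwarz, $\E(\nu+1)|D|^2\geq K^{-O(1)}$. A change of variables gives
$$
\E(\nu-1)|D|^2=\E_{x,h,h',t}(\nu-1)\Bigl(x+\sum_it_i\Bigr)\prod_{\omega\neq0}\mathcal C^{|\omega|}\Bigl(f_\omega(x+\omega\cdot h+\bar\omega\cdot t)\,\overline{f_\omega}(x+\omega\cdot h'+\bar\omega\cdot t)\Bigr),
$$
where $\bar\omega_i:=1-\omega_i$. Apply Cauchy--Schwarz $\ell$ times. At the $i$-th step, bound the factors that do not involve $t_i$ by $\nu+1$, use their product as a weight, and duplicate $t_i$. Each $f_\omega$ misses some $t_i$, so at the end we have $2^\ell$ factors $\nu-1$ and some factors $\nu+1$. In each average that arises, the factors sit at distinct vertices of a cube of dimension $4\ell$. By the Gowers--Cauchy--Schwarz inequality, $\E(\nu-1)|D|^2\ll K^{-C}$, and likewise $\E|D|^4\ll1$. Hence $\E|D|^2\geq K^{-O(1)}$, and by H\"older's inequality $\E|D|\geq K^{-O(1)}$. Replacing $f_0$ by the phase of $\overline D$ proves the claim.

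Applying the claim $2^\ell-1$ times, we may take $f_0=u$ and $|f_\omega|\leq1$ for $\omega\neq0$. For $h\in\Z_{3N}^m$ and $\epsilon\in\{0,1\}^2$ put
$$
F_h^\epsilon(x):=\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}f_{(\omega,\epsilon)}(x+\omega\cdot h).
$$
By Parseval's identity, the inner product is at most $\E_h\max_\xi|\widehat{F_h^{00}}(\xi)\widehat{F_h^{11}}(\xi)|$. Also $|\widehat{F_h^{00}}|\leq\E|u|\ll1$. So, for a dense set of $h$, both Fourier transforms are at least $K^{-O(1)}$ in modulus at a common frequency. Lemma~\ref{L:ext}, applied to $F_h^{11}$, gives an almost multilinear $\psi$ such that $|\E_xF_h^{00}(x)\e(\psi(h)x)|\geq K^{-O(1)}$ on a dense set of $h$. Finally, if $\omega_i=1$, then $x+\omega\cdot h$ is a function of $x+\sum_jh_j$ and of the $h_j$ with $j\neq i$. So the factors of $F_h^{00}$ other than $u$ can be placed in the $b_i$.
\end{proof}

\section{The major arc model}\label{S:model}

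\subsection{Setting up}\label{SS:setup}
Let $y_0$ be a large constant depending on $s$, and let
$$
y_0\leq y\leq\exp((\log N)^{1/4}),\qquad Y:=y^{1/6}.
$$
Let $p_1(n)\geq p_2(n)$ be the two largest prime factors of $n$, counted with multiplicity, with the value $1$ if they do not exist. For $f\in\CM$ we study two functions $g$ on $[N]$, each with a weight $w$:
\begin{align*}
\text{(I)}\quad&g:=f\cdot\one_{p_2>y},&&w(\chi,t):=\exp(-\DD(f,\chi(n)n^{it};N)^2);\\
\text{(II)}\quad&g:=(\log N)\,f\cdot\one_{y<p_2\leq y^2,\ p_1>\sqrt N},&&w(\chi,t):=1.
\end{align*}
In this section $\chi$ runs over the primitive characters of conductor $k\leq Y$.

\begin{lemma}[Selberg's weight]\label{L:sieve}
There is $\nu\geq0$ such that $\norm{\nu-1}_{U^{4s}[X]}\ll y^{-c}$ for all $X\geq\sqrt N$, and $\nu(n)\gg\log N/\log y$ whenever $p_2(n)\leq y^2$ and $p_1(n)>\sqrt N$.
\end{lemma}

\begin{proof}
Let $q$ run over the squarefree integers up to $N^\epsilon$ with no prime factor $\leq y^2$, where $\epsilon=\epsilon(s)$ is small. Put $S:=\sum_q1/\varphi(q)$, so that $S\gg\log N/\log y$, and
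$$
\nu:=\frac1S\Bigl(\sum_q\frac{\mu(q)}{\varphi(q)}c_q\Bigr)^2.
$$
For the $n$ in question $c_q(n)=\mu(q)$, so $\nu(n)=S$. Expand the square using $c_p^2=p-1+(p-2)c_p$. A pair $q=dr_0r_1$, $q'=dr_0r_2$ with $r=r_0r_1r_2$ contributes at most $1/(S\varphi(d)\varphi(r))$ in modulus to the coefficient of $c_r$. Thus $\nu=1+\sum_{y^2<r\leq N^{2\epsilon}}a_r\gamma_r$ with $|a_r|\leq3^{\omega(r)}r/\varphi(r)\leq\tau(r)^3$. Now apply Lemmas~\ref{L:ram} and~\ref{L:tensor}.
\end{proof}

In both cases, therefore, $|g|\ll(\log y)(\nu+1)$.

For $z\geq y_0$, let $m_z(n)$ be the largest $z^2$-smooth divisor of $n$, and put $\delta:=1/\log z$. Then
\begin{equation}\label{E:smooth}
\sum_{m\ z^2\text{-smooth}}m^{\delta-1}\ll\log z,\qquad \sum_{n\leq N}m_z(n)^\delta\ll N.
\end{equation}
The first sum is an Euler product. For the second, write $m_z(n)^\delta=\sum_{d\mid n}h(d)$ with $h\geq0$, and note that $\sum h(d)/d=\prod_{p\leq z^2}(1+O(\delta\log p/p))\ll1$.

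\subsection{Factorization}
For an interval $J$ put $\Pi_J:=\sum_{p\in J}f(p)\overline\chi(p)p^{-1-it}$. If $J\subset(y,N]$, then for every $t_0$
\begin{equation}\label{E:mean}
\sum_\chi\int_{t_0}^{t_0+Y}|\Pi_J|^2\,dt\ll\sum_{p\in J}\frac1{p\log p}.
\end{equation}
Indeed, by Gallagher's lemma \cite{Ga} the left side is
$$
\ll Y^2\int_0^\infty\sum_\chi\Bigl|\sum_{p\in J,\ x<p\leq xe^{1/Y}}f(p)\overline\chi(p)p^{-1-it_0}\Bigr|^2\frac{dx}x.
$$
The inequality of Bombieri and Davenport \cite[Th\'eor\`eme 8]{Bo} states that
$$
\sum_{k\leq Z}\log(Z/k)\sum_{\chi\bmod k}^*\Bigl|\sum_nb_n\chi(n)\Bigr|^2\ll(L+Z^2)\sum_n|b_n|^2
$$
if $(b_n)$ is supported in an interval of length $L$, on integers with no prime factor $\leq Z$. Taking $Z=x^{1/3}$, we bound the sum over $\chi$ by $O(\frac x{Y\log x}\sum p^{-2})$, and \eqref{E:mean} follows.

Let $f_y$ be the restriction of $f$ to the $y$-smooth integers, and let $*$ denote Dirichlet convolution.

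\begin{lemma}\label{L:factor}
There is a function $g'$, supported on integers with no prime factor $\leq y$ and with $\sum|g'(n)|/n<\infty$, such that $\tilde g:=f_y*g'$ satisfies $|\tilde g|\leq\log N$ on $[N]$ and $\norm{g-\tilde g}_1\ll(\log y)/y$. Moreover, $G(\chi,t):=\sum_ng'(n)\overline\chi(n)n^{-1-it}$ satisfies, for every $t_0$,
\begin{equation}\label{E:l1}
\sum_\chi\int_{t_0}^{t_0+Y}\frac{|G(\chi,t)|}{w(\chi,t)}\,dt\ll(\log y)^C.
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda:=\log y$. Let $z$ run over the numbers $y^{2^j}$, $j\geq0$, and let $z_*$ be the first of them with $z_*^\lambda>N^{1/4}$. Then $z_*>y$ and $\log z_*\asymp(\log N)/\lambda$. For $z<z_*$ put $\Theta:=z^\lambda$, $U:=\log N/\log z\geq4\lambda$, and
$$
S_z:=\{n\leq N\colon z<p_2(n)\leq z^2\}.
$$
Call $n\in S_z$ \emph{exceptional} if $p_1(n)\leq N/\Theta$, or if $n$ is divisible by the square of a prime greater than $y$. We claim that
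\begin{equation}\label{E:count}
|S_z|\ll N/U,\qquad \#\{n\in S_z\text{ exceptional}\}\ll N/(yU).
\end{equation}
By \eqref{E:smooth}, the number of $n$ with $m_z(n)>\sqrt N$ is $\ll Ne^{-U/2}\ll N/(yU)$. If $m=m_z(n)\leq\sqrt N$, then $n/m$ is $1$ or a prime, so it has $O(N/(m\log N))$ possible values. If also $p_1(n)\leq N/\Theta$, the number of values is
$$
\ll\frac{\min(N/m,N/\Theta)}{\log N}\leq\frac{N}{m\log N}\Bigl(\frac m\Theta\Bigr)^{1/\log z}.
$$
Now sum over $m$, using \eqref{E:smooth}, $\Theta^{1/\log z}=y$ and $\sum_{p>y}p^{-2}\ll1/y$. This proves \eqref{E:count}.

We specify $g'$ through its Dirichlet series. The coefficient of $\exp(\Pi_J)$ at a product $\prod p^a$ of primes in $J$ is $\prod f(p)^a/a!$. It is bounded by $1$ and agrees with $f$ on squarefree integers. Put
\begin{align*}
G_z&:=\Pi_{(N/\Theta,N]}\,\bigl(\exp(\Pi_{(z,z^2]})-1\bigr)\exp(\Pi_{(y,z]}+\Pi_{(\Theta,N]}),\\
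G_*&:=\bigl(\exp(\Pi_{(z_*,N]})-1-\Pi_{(z_*,N]}\bigr)\exp(\Pi_{(y,z_*]}).
\end{align*}
The factor $\exp(\Pi_{(\Theta,N]})$ has no effect on the coefficients with $n\leq N$. On $[N]$, the convolution of $f_y$ with the coefficients of $G_z$ is bounded by $1$ and supported in $S_z$, and it equals $f$ at the non-exceptional points of $S_z$. For $G_*$, the convolution is bounded by $1$ and supported where $p_2>z_*$. It equals $f$ there, apart from the $O(N/y)$ multiples of squares of primes greater than $y$.

By \eqref{E:mean} and Cauchy--Schwarz,
\begin{equation}\label{E:two}
\begin{gathered}
\sum_\chi\int_{t_0}^{t_0+Y}|\Pi_{(N/\Theta,N]}\Pi_{(z,z^2]}|\,dt\ll\Bigl(\frac{\log\Theta}{\log^2N}\cdot\frac1{\log z}\Bigr)^{1/2}=\frac{\lambda^{1/2}}{\log N},\\
\sum_\chi\int_{t_0}^{t_0+Y}|\Pi_{(z_*,N]}|^2\,dt\ll\frac\lambda{\log N}.
\end{gathered}
\end{equation}
In case (II), take $G:=(\log N)\,\Pi_{(N/\Theta,N]}(\exp(\Pi_{(y,y^2]})-1)$ with $\Theta=y^\lambda$. Since $|\Pi_{(z,z^2]}|\ll1$, the assertions follow from \eqref{E:count} and \eqref{E:two}.

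In case (I), take $G:=G_*+\sum G_z$, summed over the $O(\lambda)$ values $z<z_*$ with $\log z>(\log N)/y$. The omitted sets $S_z$ have $O(N/y)$ elements altogether, so the $L^1$ bound follows from \eqref{E:count}. We have $|\exp(\Pi_{(1,N]})|\asymp w\log N$. The sum of $1/p$ over each of the ranges $(1,y]$, $(z,\Theta]$ and $(z_*,N]$ is $\log\lambda+O(1)$. Hence
$$
|G_z|\ll\lambda^2w\,(\log N)\,|\Pi_{(N/\Theta,N]}\Pi_{(z,z^2]}|,\qquad |G_*|\ll\lambda^3w\,(\log N)\,|\Pi_{(z_*,N]}|^2,
$$
and \eqref{E:l1} follows from \eqref{E:two}.
\end{proof}

\subsection{The model and its properties}
Let $\Phi(v):=Y\max(0,1-|Yv-1|)$. It is supported in $[0,2/Y]$ and has integral $1$. Also $\Phi(v)=\int\phi(t)e^{itv}\,dt$ with $\phi(t)\ll\min(1,Y^2/t^2)$. For $n\in[N]$ define
$$
g^\sharp(n):=\sum_{q\leq Y}\sum_{m\geq1}\frac{\tilde g(m)}m\,c_q(n-m)\,\Phi\Bigl(\log\frac nm\Bigr).
$$
Only $m\leq N$ contribute. For $R\geq0$ put
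$$
\mathcal E(R):=(\log y)^C\sup_{\chi,\,t}\ w(\chi,t)\,\tau(k)^C\max(k(1+|t|),R)^{-\sigma}.
$$
The divisor bound gives $\mathcal E(R)\ll(\log y)^CR^{-\sigma/2}$ for $R\geq1$.

\begin{proposition}\label{P:model}
\leavevmode
\begin{enumerate}
\item For each integer $\ell\geq1$ we have $\norm{g^\sharp}_\ell\ll_\ell(\log y)^{O_\ell(1)}$.
\item For $0\leq R\leq y$ we have $\dist_R(g^\sharp)\ll y^{-1/7}+\mathcal E(R)$.
\item For $q_0\leq Y$, $x\leq N$ and any $a$, we have $\sum_{n\leq x,\ n\equiv a\,(q_0)}(g-g^\sharp)(n)\ll Ny^{-c}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\chi$ and $r\in\N$, write $r=r_1r_2$, where every prime factor of $r_1$ divides $k$ and $(r_2,k)=1$. Put
$$
\xi_{\chi,r}(n):=\one_{r_1\mid n}\,\chi(n/r_1)\,\gamma_{r_2}(n),\qquad q:=kr.
$$
Expanding $\chi$ by Gauss sums shows that $\xi_{\chi,r}$ is a combination of the functions $\e(an/q)$ with $(a,q)=1$. It has mean square $\varphi(q)/(qr)$, and $\xi_{\chi,r}(bn)=\chi(b)\xi_{\chi,r}(n)$ for $(b,q)=1$. So, for fixed $q$, these $\varphi(q)$ functions form an orthogonal basis of the span of those exponentials. Therefore
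$$
c_q(n-m)=\sum_{(\chi,r)\colon kr=q}\frac{qr}{\varphi(q)}\,\xi_{\chi,r}(n)\,\overline{\xi_{\chi,r}(m)}.
$$
The support of $g'$ is coprime to every $q\leq Y$. It follows that
\begin{equation}\label{E:expand}
g^\sharp(n)=\sum_\chi\int\phi(t)\,G(\chi,t)\,P_{\chi,t}(n)\,n^{it}\,dt,\qquad P_{\chi,t}:=\sum_{r\leq Y/k}a_r\xi_{\chi,r},
\end{equation}
where $a_r=a_r(\chi,t):=\frac{qr}{\varphi(q)}\sum_mf_y(m)\overline{\xi_{\chi,r}(m)}m^{-1-it}$. Since $|\xi_{\chi,r}(m)|\leq(m,r)/r$, we have $a_r\ll\tau(r)(\log y)^2$. Hence
$$
|P_{\chi,t}(n)|\ll(\log y)^4\sum_{d\mid n,\ d\leq Y}\tau(d).
$$
The right side has $L^\ell$-norm $\ll_\ell(\log y)^{O_\ell(1)}$. With \eqref{E:l1} and $w\leq1$, this proves (1). It also shows that the range $|t|>Y^2$ in \eqref{E:expand} contributes $O(y^{-1/7})$ to the $L^{2^s}$-norm.

For (2), let $|t|\leq Y^2$. Split $P_{\chi,t}$ into $O(\log y)$ blocks $P_D$, in which $D\leq kr<2D$ and $D=2^ik$. The function $\one_{r_1\mid n}\chi(n/r_1)$ has $U^s$-norm $r_1^{-(s+1)\sigma}\norm\chi_{U^s}$, and its period is coprime to every $r_2$. By Proposition~\ref{P:char} and Lemma~\ref{L:ram},
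$$
\norm{P_D}_{U^s}\ll(\log y)^2\sum_{r_1}\tau(r_1)\,r_1^{-(s+1)\sigma}\,\tau(k)^Ck^{-\sigma}\Bigl(\frac D{kr_1}\Bigr)^{-\sigma}\ll(\log y)^2\tau(k)^{C'}D^{-\sigma}.
$$
Let $W$ be given by Lemma~\ref{L:arch} with $T:=R/(4D)$. Then $P_DW\in\CT_N(R)$. Lemma~\ref{L:tensor}, applied to $P_D\cdot(n^{it}-W)\one_{[N]}$, gives
$$
\dist_R(P_D\,n^{it})\ll(\log y)^3\tau(k)^{C'}\max(k(1+|t|),R)^{-\sigma}+N^{-c}.
$$
Summing over $D$ and using \eqref{E:expand} and \eqref{E:l1}, we obtain (2).

For (3), fix $m$ and $q$. The function $n\mapsto\one_{n\equiv a\,(q_0)}c_q(n-m)$ has period $qq_0$ and mean $\one_{q\mid q_0}c_q(a-m)/q_0$. The sum of these means over $q\leq Y$ is $\one_{m\equiv a\,(q_0)}$. As $\Phi$ has total variation $2Y$, partial summation gives
$$
\sum_{\substack{n\leq x\\ n\equiv a\,(q_0)}}g^\sharp(n)=\sum_{\substack{m\leq x\\ m\equiv a\,(q_0)}}\tilde g(m)\int_0^{\log(x/m)}\Phi(v)e^v\,dv+O(Y^5\log^2N).
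$$
The integral is $O(1)$, and it is $1+O(1/Y)$ if $m\leq xe^{-2/Y}$. By Lemmas~\ref{L:sieve} and~\ref{L:factor} and by \eqref{E:basic}, the sum of $|\tilde g|$ over an interval $J\subset[N]$ is $\ll(|J|+Ny^{-c})\log y$. Together with the bound on $\norm{g-\tilde g}_1$, this proves (3).
\end{proof}

\section{The structure theorems}\label{S:proofs}

\subsection{Degree lowering}

\begin{proposition}\label{P:key}
In both cases of Section~\ref{SS:setup} we have $\norm{g-g^\sharp}_{U^s[N]}\ll y^{-c}$. Consequently, for $0\leq R\leq y$,
\begin{equation}\label{E:key}
\dist_R(g)\ll y^{-c}+\mathcal E(R).
\end{equation}
\end{proposition}

\begin{proof}
Let $K:=y^{c_1}$ with $c_1$ small. None of the exponents in the bounds $K^{O(1)}$ below depends on $c_1$. So we may choose $c_1$ small enough that all these bounds are smaller than the powers of $y$ that occur. We then choose $y_0$ so large that the powers of $\log y$ that occur are at most $K$.

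Put $u:=g-g^\sharp$ and $u':=g-g^\sharp\one_{|g^\sharp|\leq K}$. Then $|u'|\leq2K(\nu+1)$. Proposition~\ref{P:model}(1), with $\ell$ large in terms of $c_1$, gives $\norm{u-u'}_{2^s}\leq1/y$.

Suppose that $\norm u_{U^{m+2}[N]}\geq K^{-O(1)}$ for some $0\leq m\leq s-2$. Lemma~\ref{L:detect}, applied to $u'$, gives an almost multilinear $\psi$ with $\Lambda(u;\psi)\geq K^{-O(1)}$, where $\Lambda:=\Lambda_{3N}$. We claim that $\psi$ is major. One of $\Lambda(g^\sharp;\psi)$ and $\Lambda(g;\psi)$ is at least $K^{-O(1)}$.

\emph{The case of $g^\sharp$.} Apply Proposition~\ref{P:model}(2) with $R$ a large fixed power of $K$, and use Lemma~\ref{L:Lambda}(4). We can then replace $g^\sharp$ by an element of $\CT_N(R)$, whose coefficients are at most $K^{O(1)}$ by \eqref{E:coef}. So $\Lambda(v;\psi)\geq K^{-O(1)}$ for some $v(n)=\e(\theta n)\one_{[N]}(n)$, with $\theta$ a frequency from \eqref{E:T}.

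If $m=0$, then $\norm{\psi+\theta}\leq K^{O(1)}/N$, so $\psi$ is major. If $m\geq1$, each $\Delta_dv$ is a unimodular constant times the indicator of an interval. By Lemma~\ref{L:Lambda}(2), $\norm{\square\psi}\leq K^{O(1)}/N$ on a dense set, and $\psi$ is major by Lemma~\ref{L:rigid}.

\emph{The case of $g$.} We use Ramar\'e's identity. Let $I$ be the set of primes in $(y,y']$, and let $\omega_I(b)$ be the number of primes in $I$ that divide $b$. Put $\beta(b):=f(b)\epsilon(b)/(\omega_I(b)+1)$, where
\begin{align*}
y'&:=\min(\sqrt N,\exp(K^{C'})),&\epsilon&:=\one_{p_1>y}&&\text{in case (I)},\\
y'&:=y^2,&\epsilon&:=(\log N)\one_{p_2\leq y^2,\ p_1>\sqrt N}&&\text{in case (II)},
\end{align*}
and $C'$ is large. Let $g_1(n):=\sum_{pb=n,\ p\in I}f(p)\beta(b)$ for $n\in[N]$. This function obeys the same trivial bound as $g$, and it is supported on the set that defines $g$. It equals $g(n)$ unless $n$ is divisible by the square of a prime in $I$, or $p_2(n)>y'$ and $\omega_I(n)=0$.

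The first exception contributes $O((\log y)/y)$ to $\norm{g-g_1}_1$; in case (II) we use \eqref{E:count} for this. The second occurs only in case (I) with $y'<\sqrt N$. There the upper bound sieve bounds its contribution by $O(\log y/\log y')=O(K^{1-C'})$. Thus $\Lambda(g_1;\psi)\geq K^{-O(1)}$.

Cover $I$ by few ranges $(A,2A]$ with $y\leq A\leq\sqrt N$. For one of them, in the notation of Proposition~\ref{P:bil},
$$
\sum_{A<p\leq2A}p^{-1}\Lambda(v_p;\psi)\geq K^{-O(1)}.
$$
By Lemma~\ref{L:sieve}, $\norm{\,|\beta|\,}_{U^{m+2}[B]}\ll\log y$. Proposition~\ref{P:bil} now shows that $\psi$ is major, and the claim is proved.

If $m\geq1$, parts (1) and (4) of Lemma~\ref{L:Lambda} give $\norm u_{U^{m+1}[N]}\geq K^{-O(1)}$. So, if $\norm u_{U^s[N]}\geq1/K$, we can descend to $m=0$. There we get $|\sum_nu(n)\e(\psi n)|\geq K^{-O(1)}N$, where $\psi$ is within $K^{O(1)}/N$ of a fraction of denominator $q_0\leq K^{O(1)}$. By partial summation, this contradicts Proposition~\ref{P:model}(3). Hence $\norm u_{U^s[N]}<1/K$, and \eqref{E:key} follows from Proposition~\ref{P:model}(2).
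\end{proof}

From now on, $c_2\in(0,1)$ denotes the exponent in \eqref{E:key}, and $y_j:=y_0^{2^j}$. Both theorems proved next are trivial for bounded $N$, so we assume that $N$ is large.

\subsection{Proof of Theorem~\ref{T:main}}
We may assume that $R\leq(\log N)^{2^{s+1}}$, since the first term of the bound is $O(1/\log N)$ at that value and $\CT_N(R)$ increases with $R$. Let $y=y_J$ be the least of the $y_j$ with $y^{c_2}\geq R$. Then $y\ll R^{O(1)}$, so $y$ lies in the range of Section~\ref{SS:setup}. Let $g$ be the function of case (I) for $y$, and let $g_j$ be the function of case (II) for $y_j$. On $[N]$,
$$
f=g+\frac1{\log N}\sum_{j<J}g_j+f\one_{p_2\leq y_0,\ p_1>\sqrt N}+f\one_{p_2\leq y,\ p_1\leq\sqrt N}.
$$
For $k\leq y$ we have $\tau(k)\ll\CL(R)^{O(1)}$, and also $\log y\ll\CL(R)^{O(1)}$. So \eqref{E:key} gives
$$
\dist_R(g)\ll R^{-\sigma}\CL(R)^C.
$$
Applying \eqref{E:key} to $g_j$ at level $\min(R,y_j)$, we get
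$$
\sum_{j<J}\dist_R(g_j)\ll\sum_{j<J}\Bigl(y_j^{-c_2}+(\log y_j)^C\bigl(y_j^{-\sigma/2}+R^{-\sigma/2}\bigr)\Bigr)\ll1.
$$
The third term is $O(\nu/\log N)$, where $\nu$ is the weight for $y_0$. Its $U^s$-norm is therefore $O(1/\log N)$.

In the support of the last term, either $n\leq N^{3/4}$ or $m_y(n)>N^{1/4}$. By \eqref{E:smooth}, this set has density $O(N^{-1/(4\log y)})$. So the last term has $L^{2^s}$-norm $O(1/\log N)$. Adding the four estimates proves the theorem. \qed

\subsection{Proof of Theorem~\ref{T:halasz}}
The mean of $\sum_{p\leq N}f(p)p^{-1-it}$ over $|t|\leq1$ is $O(\sum_p1/(p\log p))=O(1)$. Hence $H\gg1/\log N$. Let $y$ be the least of the $y_j$ with $y^{-c_2}\leq H$, so that $y\ll H^{-O(1)}$. By \eqref{E:key} in case (I), with $R=0$,
$$
\norm{f\one_{p_2>y}}_{U^s[N]}\ll H\,\CL(16/H)^C.
$$
By Lemma~\ref{L:sieve}, the function $f\one_{p_2\leq y,\ p_1>\sqrt N}$ has norm $\ll\log y/\log N\ll H\log(16/H)$. The remaining part of $f$ has norm $O(1/\log N)$, as in the previous proof. \qed

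\section{Optimality and the least period}\label{S:lower}

Let $\chi$ be non-principal modulo a prime $p$. If $h\in\Z_p^{s-1}$ has a zero coordinate, then $\E\Delta_h\chi=1-O(1/p)$. Hence
\begin{equation}\label{E:charlower}
\norm\chi_{U^s}^{2^s}\geq\frac{s-1}p-O\Bigl(\frac1{p^2}\Bigr),
\end{equation}
and in particular $\norm\chi_{U^s}\gg p^{-\sigma}$.

Now let $\chi$ be primitive modulo $q$, let $q\mid M$, and let $v\colon\Z_M\to\C$. Average $v$ over translations by multiples of $q$ to obtain a function $v_1$ on $\Z_q$. Then form $\E_{a\in\Z_q^\times}\overline\chi(a)v_1(a\,\cdot)$. Neither operation increases the $U^s$-norm. By primitivity, the result is a multiple of $\chi$, and it has the same inner product with $\chi$ as $v$ does. Therefore
\begin{equation}\label{E:proj}
\norm v_{U^s(\Z_M)}\geq\frac q{\varphi(q)}\,|\E_{\Z_M}v\overline\chi|\,\norm\chi_{U^s}.
\end{equation}

\subsection{Proof of Theorem~\ref{T:lower}}
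It suffices to give one example for each of the two terms. Let $h\in\CT_N(R)$. We may assume that $\norm{f-h}_{U^s[N]}\leq1$, so that the coefficients of $h$ are $O(1)$ by \eqref{E:coef}.

Suppose that $s\geq3$ and $R$ is large. Choose a constant $p_0$ such that the right side of \eqref{E:charlower} is at least $3/(2p)$ for $p\geq p_0$. Let $q_1$ be the longest product of consecutive primes, starting from $p_0$, that does not exceed $\sqrt R$. Let $q:=q_1p$, with $p\in(R/q_1,2R/q_1]$ prime. Then $q$ is squarefree and has $\gg\log R/\log\log R$ prime factors. A primitive character $\chi$ modulo $q$ thus satisfies $\norm\chi_{U^s}\gg R^{-\sigma}\CL(R)^c$. If $s=2$ or $R$ is bounded, take $q_1=1$ instead, which gives $\norm\chi_{U^s}\gg R^{-\sigma}$.

Take $f=\chi$. Since $R<q\leq2R$, the frequencies of $\chi$ are at distance $\gg R^{-2}$ from those of $h$. Hence $\E_{[N]}h\overline\chi\ll R^5/N$. Apply \eqref{E:proj} to $v=(\chi-h)\one_{[N]}$, with $M$ a multiple of $q$ in $[3N,4N]$. This gives $\norm{f-h}_{U^s[N]}\gg\norm\chi_{U^s}$.

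For the second term we use the example from \cite{MV}. Let $f(p):=\e(\sqrt2\,p)$ for primes $N/2<p\leq N$, and let $f$ vanish at all other prime powers. The number $\sqrt2$ is at distance $\gg R^{-2}$ from the frequencies of $h$, modulo $1$. By \eqref{E:basic},
$$
\norm{f-h}_{U^s[N]}\gg|\E_{n\in[N]}(f-h)(n)\e(-\sqrt2\,n)|\gg1/\log N.\qquad\qed
$$

\subsection{Proof of Theorem~\ref{T:period}}
Let $\ve$ be small. Choose an integer $R=\ve^{-2^s-o(1)}$ such that $R^{-\sigma}\CL(R)^C$ is a small multiple of $\ve$. Put
$$
Q:=\operatorname{lcm}(1,\dots,R),\qquad \eta:=R^{-4/\sigma},\qquad R':=\lceil4Q/\eta\rceil,\qquad L:=\lfloor\eta N/Q\rfloor.
$$
Then $\log Q\asymp R$. If $L=0$, then \eqref{E:FH} holds with $f_\st=f$.

Otherwise $\log N\gg R$. By Theorem~\ref{T:main} and \eqref{E:basic}, there is $h\in\CT_N(R)$ with $\norm{f-h}_{U^s(\Z_N)}\leq\ve/3$, and by \eqref{E:coef} its coefficients are $O(1)$. Identify $[N]$ with $\Z_N$ and put
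$$
f_\st(n):=\E_{i\in[L]}f(n+iQ).
$$
Then $|f_\st|\leq1$ and $|f_\st(n+Q)-f_\st(n)|\leq2/L\leq R'/N$. For $i\in[L]$, the difference $h(n+iQ)-h(n)$ is $O(R^3\eta)$ outside a set of at most $\eta N$ points, and it is $O(R^2)$ everywhere. Its $L^{2^s}$-norm is therefore $O(R^{-2})$. Hence
$$
\norm{f-f_\st}_{U^s(\Z_N)}\leq2\ve/3+O(R^{-2})\leq\ve.
$$

Conversely, suppose that \eqref{E:FH} can be achieved with some $Q$ and $R'$. Let $p\nmid Q$ be an odd prime, let $f=\chi$ be non-principal modulo $p$, and let $N\to\infty$ through multiples of $p$. The near periodicity of $f_\st$ gives $(1-\e(aQ/p))\,\E f_\st(n)\e(an/p)\to0$ for all $a$. It follows that $\E f_\st\overline\chi\to0$. By \eqref{E:proj}, applied to $f_\un$, we get $\ve\geq\norm\chi_{U^s}\gg p^{-\sigma}$. So $Q$ is divisible by every odd prime below $c\ve^{-2^s}$, and $\log Q\gg\ve^{-2^s}$. \qed

\begin{thebibliography}{99}

\bibitem{Bo} E.~Bombieri, \emph{Le grand crible dans la th\'eorie analytique des nombres}, Ast\'erisque 18, 1974.

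\bibitem{BG} R.~de la Bret\`eche and A.~Granville, Exponential sums with multiplicative coefficients and applications, arXiv:2103.16648.

\bibitem{CFZ} D.~Conlon, J.~Fox and Y.~Zhao, A relative Szemer\'edi theorem, \emph{Geom. Funct. Anal.} 25 (2015), 733--762.

\bibitem{DK} P.~Dodos and V.~Kanellopoulos, Uniformity norms, their weaker versions, and applications, \emph{Acta Arith.} 203 (2022).

\bibitem{FH} N.~Frantzikinakis and B.~Host, Higher order Fourier analysis of multiplicative functions and applications, \emph{J. Amer. Math. Soc.} 30 (2017), 67--157.

\bibitem{Ga} P.~X.~Gallagher, A large sieve density estimate near $\sigma=1$, \emph{Invent. Math.} 11 (1970), 329--339.

\bibitem{Go} W.~T.~Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} 11 (2001), 465--588.

\bibitem{GHS} A.~Granville, A.~Harper and K.~Soundararajan, A new proof of Hal\'asz's theorem, and its consequences, \emph{Compos. Math.} 155 (2019), 126--163.

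\bibitem{GL} A.~Granville and Y.~Lamzouri, Large values of exponential sums with multiplicative coefficients, arXiv:2604.02306.

\bibitem{GT} B.~Green and T.~Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.

\bibitem{GTZ} B.~Green, T.~Tao and T.~Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012), 1231--1372.

\bibitem{HW} X.~He and M.~Wang, Discorrelation of multiplicative functions with nilsequences and its application on coefficients of automorphic $L$-functions, arXiv:2110.11699.

\bibitem{KM} O.~Klurman and A.~P.~Mangerel, Effective asymptotic formulae for multilinear averages of multiplicative functions, arXiv:1708.03176.

\bibitem{Le} J.~Leng, Efficient equidistribution of nilsequences, arXiv:2312.10772.

\bibitem{LSS} J.~Leng, A.~Sah and M.~Sawhney, Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm, arXiv:2402.17994.

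\bibitem{Ma} L.~Matthiesen, Generalized Fourier coefficients of multiplicative functions, arXiv:1405.1018.

\bibitem{Mi} L.~Mili\'cevi\'c, Quasipolynomial inverse theorem for the $\mathsf U^4(\mathbb F_p^n)$ norm, arXiv:2410.08966.

\bibitem{MV} H.~L.~Montgomery and R.~C.~Vaughan, Exponential sums with multiplicative coefficients, \emph{Invent. Math.} 43 (1977), 69--82.

\bibitem{PP} S.~Peluse and S.~Prendiville, Quantitative bounds in the nonlinear Roth theorem, arXiv:1903.02592.

\bibitem{Ta} T.~Tao, Product set estimates for non-commutative groups, \emph{Combinatorica} 28 (2008), 547--594.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen, Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions, arXiv:2107.02158.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{Te} J.~Ter\"av\"ainen, Quantitative Gowers uniformity of the primes in intervals of length $X^{5/8+\varepsilon}$, arXiv:2610.03707.

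\bibitem{Xi} R.~Xiao, Pythagorean pairs in boxes of prime powers, arXiv:2610.11965.

\end{thebibliography}

\end{document}
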